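\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Sh{\mathbb{S}}
\def\calW{\mathcal{W}}
\def\calN{\mathcal{N}}
\def\calD{\mathcal{D}}
\def\calB{\mathcal{B}}

\begin{document}

\title{On syzygy sequences and free homotopy classes\\ in the three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the planar Newtonian three-body problem with negative energy and small nonzero
angular momentum. For all positive masses, we prove that every free homotopy class of the
shape sphere minus the collisions is realized by a motion which is periodic up to a rotation.
This was known for equal or nearly equal masses. If no mass exceeds six times the sum of the
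other two, we prove that every bi-infinite sequence of the symbols $1,2,3$ is exactly the
sequence of syzygies of a bounded motion. The motions are assembled from orbits that leave
the triple collision and return to it. We construct these orbits starting from the minimal
action from triple collision, which is H\"older continuous up to the collisions.
\end{abstract}

\section{Introduction}

Let $X$ be the space of configurations $x=(x_1,x_2,x_3)\in\C^3$ of three masses
$m_1,m_2,m_3>0$ with center of mass at the origin. We write $r=|x|$ for the norm of the mass
scalar product, and $r_{ij}=|x_i-x_j|$. The motions are the solutions of $\ddot x=\nabla U$,
where
$$U(x)=\sum_{i<j}m_im_j\,r_{ij}^{-1}\,.$$
Their energy and angular momentum are denoted by $h$ and $\omega$. A motion is
\textsl{relative periodic} if $x(t+T)=e^{i\theta}x(t)$ for some $T>0$, some $\theta$ and all
$t$.

The \textsl{shape} $s$ of a nonzero configuration is its class in the sphere
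$\Sh=(X\setminus\{0\})/\C^*$. The collinear shapes form the equator. The three binary
collisions cut it into open arcs $C_1,C_2,C_3$, and on $C_k$ the body $k$ lies between the
other two. The equilateral shapes are $L_+$ in the northern hemisphere and $L_-$ in the
southern one. We call $\Sh_0$ the sphere minus the three collisions.

\subsection{Syzygies and free homotopy classes.}

A \textsl{syzygy} of type $k$ is an instant at which the shape lies in $C_k$. Listing the
types in order gives the syzygy sequence of a motion. For a loop in $\Sh_0$, this sequence
and the initial hemisphere determine the free homotopy class. A \textsl{stutter}, that is, a
pair of equal consecutive symbols, can be removed by a homotopy.

W.-Y. Hsiang asked whether every free homotopy class is realized by a motion. This is the
three-body case of the third of Montgomery's open questions, ``Is every braid realized?''
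\cite{Mont-book}; see also \cite{Mont-halfway}. For strong force potentials one can minimize
the action in a class \cite{Mont-braid}, but for the Newtonian potential such minimizers may
have collisions. Moeckel and Montgomery \cite{MM}, building on \cite{Moeckel-chaos}, realized
all the classes for equal or nearly equal masses and small nonzero angular momentum. In
their motions each symbol is repeated many times in a row. As far as we know, two questions
have remained open: whether all the syzygy sequences occur, even for equal masses, and
whether all the classes occur for arbitrary masses. We answer the first for an explicit
range of masses, and the second completely.

\begin{theorem}\label{thm.syzygy}
Suppose that no mass exceeds six times the sum of the other two. There is $\omega_0>0$ such
that, if $h<0$ and $0<\omega^2|h|<\omega_0^2$, then every element of $\{1,2,3\}^\Z$ is the
syzygy sequence of a bounded motion without collisions, defined for all time, with energy
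$h$ and angular momentum $\omega$. If the sequence is periodic, the motion can be chosen
relative periodic.
\end{theorem}

\begin{theorem}\label{thm.classes}
For any positive masses there is $\omega_0>0$ such that, if $h<0$ and
$0<\omega^2|h|<\omega_0^2$, then every free homotopy class of $\Sh_0$ is realized by a
relative periodic motion without collisions, with energy $h$ and angular momentum $\omega$.
\end{theorem}

No cancellation of stutters is involved in theorem \ref{thm.syzygy}. The method gives nothing
for $\omega=0$, and we do not control the rotation angle $\theta$.

\subsection{The minimal action from triple collision.}

Let $\phi(x,y,T)$ be the minimum of the action
$A(\gamma)=\int_0^T(\frac12|\dot\gamma|^2+U(\gamma))\,dt$ over the curves from $x$ to $y$.
The idea behind Maderna's weak KAM theory \cite{Maderna} is that $\phi$ admits bounds which
ignore the collisions. By proposition 9 of that paper, there is a constant $C$ such that
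\begin{equation}\label{eq.maderna}
\phi\left(x,y,|x-y|^{3/2}\right)\leq C\,|x-y|^{1/2}
\end{equation}
for all configurations $x\neq y$, with or without collisions. This allows us to take the
triple collision as a base point, and to study $g(y)=\phi(0,y,1)$ on a \textsl{closed} sector
of collinear configurations. Two minimizers with the same endpoint and matching velocities
form an orbit which leaves the triple collision, has a single syzygy, and collides again.
In section \ref{s.action} we deduce from (\ref{eq.maderna}) and a convexity argument that
these orbits form a compact set of odd degree. Section \ref{s.near} shows that such sets can
be concatenated in any order when $\omega$ is small. This proves theorem \ref{thm.syzygy}.

If one mass is dominant, the minimizers may be collinear. In section \ref{s.all} we
therefore minimize on a line, from the triple collision to a binary collision, and we find
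the required planar orbits near these minimizers. The last section contains the explicit
computation which gives the number six.

The scheme of following orbits of triple collision with small angular momentum is due to
Moeckel \cite{Moeckel-chaos}. Connections between the Lagrange and Euler rest points, and
the orbits produced by spiraling near the latter, go back to \cite{Devaney,Moeckel-near}.
Minimizers and first syzygies were studied together in \cite{MMV}. We prove all that we need
on these subjects. Besides (\ref{eq.maderna}) and classical facts, we use Marchal's theorem
\cite{Marchal,Chenciner,FT}: in a Euclidean space of dimension at least two, a minimizer with
fixed ends and fixed time has no collision at interior times.

\section{Motions near triple collision}\label{s.near}

By scaling and time reversal, it is enough to prove the theorems for $h=-1$ and $\omega>0$.
Motions are considered up to rotation.

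\subsection{The reduced equations.}

Write $U=V(s)/r$, and give $\Sh$ the quotient metric of the unit sphere of $X$. Following
McGehee \cite{McGehee}, let a prime denote $d/d\tau=r^{3/2}d/dt$, and set $v=r^{1/2}\dot r$
and $j=\omega r^{-1/2}$. The equations of motion and the energy relation are
\begin{equation}\label{eq.reduced}
\begin{gathered}
r'=vr\,,\qquad v'=\tfrac12(|s'|^2+j^2)+hr\,,\qquad
\nabla_\tau s'+\tfrac12vs'+2j\,is'=\nabla V\,,\\
v^2+j^2+|s'|^2=2V+2hr\,.
\end{gathered}
\end{equation}
We also have the Lagrange-Jacobi identity $\frac{d}{dt}(r\dot r)=U+2h$. It shows that the
action of a motion on $[0,1]$ is
\begin{equation}\label{eq.virial}
A=\big[\,2r\dot r\,\big]_0^1-3h\,.
\end{equation}
Let $\xi$ and $\eta$ be the longitude and the latitude on $\Sh$. If $\omega=0$, the reflection
$\eta\mapsto-\eta$ and the time reversal are symmetries. Hence a motion with $\omega=0$ is
either collinear or transverse to the equator.

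The critical points of $V$ are $L_\pm$, where $V$ takes its minimum $V_0$, and one Euler
shape $E_k$ in each $C_k$. The eigenvalues $\kappa$ of $D^2V/V$ at these points are
classical \cite{SM}. At $L_\pm$ they satisfy
$$\kappa_1,\kappa_2>0\,,\qquad \kappa_1+\kappa_2=3\,.$$
At $E_k$ they are $1+2\mu_k$ along the equator and $1-\mu_k$ across it, with $\mu_k>1$.

For $\omega=0$ each critical point gives a rest point of (\ref{eq.reduced}) with $r=0$,
$s'=0$ and $v=\sqrt{2V}$. Near it we use coordinates $(r,z)$ on the energy level, where
$z=(s,s')\in\R^4$ vanishes at the rest point. The solutions of the linearized equations
behave like $r^\lambda$, where $2\lambda^2+\lambda=\kappa$. For $\kappa>0$ one root is
positive and the other is less than $-1/2$. For $\kappa=1-\mu_k$ both roots have negative
real part. We say that $E_k$ is \textsl{spiraling} if $\mu_k>9/8$; these two roots are then
$-\frac14\pm i\alpha$ with $\alpha>0$. Proposition \ref{p.euler} shows that $E_k$ is
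spiraling whenever $m_k$ is at most six times the sum of the other masses.

By the theorems of Sundman and Siegel \cite{SM}, a motion ejected from triple collision has
$\omega=0$ and lies in the unstable manifold of one of these hyperbolic rest points. For
$E_k$ this manifold consists of collinear motions. For $L_+$ it is locally a graph over the
variables $(r,s)$. We denote by $\calW$ the set of motions of energy $-1$ ejected from $L_+$,
with the topology of the local unstable manifold modulo the flow.

For $\omega=0$, the scale invariant Sundman function
$$\Lambda=v^2-2hr=2V-|s'|^2$$
satisfies $\Lambda'=v|s'|^2$.

\begin{lemma}\label{l.sundman}
Given a neighborhood of $z=0$, there is $\epsilon>0$ with the following property. If a motion
ejected from $L_+$ at $t=0$ satisfies $|h|r\leq\epsilon$ on $(0,t_0]$ and
$\Lambda(t_0)\leq2V_0+\epsilon$, then $z$ stays in that neighborhood on $(0,t_0]$.
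\end{lemma}

\begin{proof}
For small $\epsilon$ the function $r\dot r$ increases. Thus $v>0$, $\Lambda$ increases from
$2V_0$, and $v^2\geq V_0$. Fix a small $\beta>0$ and take $\epsilon<\beta$. In the annulus
$V_0+\beta\leq V\leq V_0+2\beta$ we have $|s'|^2\geq\beta$. Since $d\Lambda=v|s'|\,|ds|$,
crossing it would increase $\Lambda$ by a positive amount independent of $\epsilon$. So for
small $\epsilon$ we have $V\leq V_0+2\beta$ and $|s'|^2\leq4\beta$ on $(0,t_0]$.
\end{proof}

\subsection{Binary collisions.}\label{ss.binary}

Let $\omega=0$, and let $G_{12}$ be the center of mass of the bodies $1$ and $2$. Near their
collision, rotate the configuration so that $x_3-G_{12}=\rho>0$, and write $x_2-x_1=w^2$.
By the Levi-Civita regularization, in the time $\int|w|^{-2}dt$ the variables $\rho$,
$\dot\rho$, $w$ and $|w|^2\dot w$ satisfy equations which are smooth at $w=0$ and depend
smoothly on $h$. Moreover $|w|^2\dot w\neq0$ at $w=0$. The real axis of the $w$-plane
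corresponds to $C_2$ and the imaginary axis to $C_1$. The reflections in both axes are
symmetries. Therefore a motion which reaches $w=0$ and is not collinear is transverse there
to both axes. The other two binary collisions are treated in the same way.

\subsection{Passing by the triple collision.}

For $\gamma\in\calW$ and small $\delta>0$, let $\gamma[\delta]$ be the state of $\gamma$ at
the first time when $r\dot r=\delta$.

\begin{proposition}\label{p.passage}
Let $K\subset\calW$ be compact and let $\delta>0$ be small enough. For all small $\omega>0$
and all $\gamma_1,\gamma_2\in K$, there is an arc of motion with energy $-1$ and angular
momentum $\omega$, whose shape stays in the open northern hemisphere, and such that
\begin{enumerate}
\item it depends continuously on $(\gamma_1,\gamma_2)$;
\item as $\omega\to0$, its final state tends to $\gamma_2[\delta]$, and its initial state tends
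to $\gamma_1[\delta]$ with the velocity reversed, uniformly on $K\times K$.
\end{enumerate}
The same holds in the southern hemisphere for the reflected motions.
\end{proposition}

\begin{proof}
For small $r$ the function $r\dot r$ increases, so we can define a new time $\sigma$ by
$r\dot r=\omega\sinh\sigma$. Put $n=(v^2+j^2)^{1/2}$ and $\nu=\omega^2\cosh^2\sigma$. Then
$$v=n\tanh\sigma\,,\quad j=\frac{n}{\cosh\sigma}\,,\quad \sigma'=\frac{V-2r}{n}\,,\quad
n^2=2V-|s'|^2-2r\,,\quad rn^2=\nu\,.$$
The last two relations give $r$ and $n$ as smooth functions of $(z,\nu)$ near $(0,0)$. Hence
(\ref{eq.reduced}) takes the form
\begin{equation}\label{eq.passage}
dz/d\sigma=Z(z,\nu,\tanh\sigma,1/\cosh\sigma)\,,
\end{equation}
where $Z$ is smooth and vanishes for $z=0$. We solve it on $[-\ell,\ell]$, where
$\omega\sinh\ell=\delta$. On this interval $\nu\leq\delta^2+\omega^2$.

Let $M(\sigma)$ be the derivative $\partial_zZ$ at $z=0$, $\nu=0$. Its limits at $\pm\infty$
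are hyperbolic, and their stable and unstable spaces are graphs over the $s$-plane. By lemma
\ref{l.bounded} below, $dz/d\sigma=Mz$ has no bounded solution other than zero. It therefore
has an exponential dichotomy on $\R$, whose spaces tend at $\pm\infty$ to those of the limit
matrices \cite{Coppel}. Consequently, for large $\ell$ the problem
$$dz/d\sigma=Mz+f\,,\qquad s(-\ell)=s_1\,,\qquad s(\ell)=s_2$$
has a unique solution, and $\sup|z|\leq C(|s_1|+|s_2|+\sup|f|)$ with $C$ independent of
$\ell$. On the ball $|z|\leq\epsilon$, the Lipschitz constant of $Z-Mz$ is
$O(\epsilon+\delta^2+\omega^2)$. Fix a small $\epsilon$. By contraction, for $s_1,s_2$ in a
small disc independent of $\delta$ and $\omega$, equation (\ref{eq.passage}) has a unique
solution with these boundary values and $\sup|z|\leq\epsilon$. It is continuous in
$(s_1,s_2)$.

Take $\delta$ so small that the motions of $K$ satisfy $|z|\leq\epsilon$, with shape in that
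disc, until $r\dot r=\delta$. Let $s_k$ be the shape of $\gamma_k[\delta]$. Shift $\sigma$ by
$\ell$ and let $\omega\to0$, along any convergent sequence of pairs $(\gamma_1,\gamma_2)$.
Every limit of our solutions satisfies
$$dz/d\sigma=Z(z,\delta^2e^{2\sigma},1,0)\ \textrm{ on }(-\infty,0]\,,\qquad
|z|\leq\epsilon\,,\qquad s(0)=s_2\,.$$
This is the equation of motion for $\omega=0$, with $r\dot r=\delta e^\sigma$. The same
contraction argument on the half line shows that $\gamma_2$ is the only solution. The initial
state is treated in the same way, and so is $L_-$.
\end{proof}

It remains to exclude bounded solutions. The proof is a linearized form of the decomposition
of the action into Keplerian actions, used for the Lagrange motions in
\cite{Venturelli-Lagrange}; compare also \cite{HLS}.

\begin{lemma}\label{l.bounded}
The only bounded solution of $dz/d\sigma=M(\sigma)z$ on $\R$ is zero.
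\end{lemma}

\begin{proof}
This is the shape equation linearized along the parabolic Lagrange motion
$r=\omega^2(1+u^2)/2V_0$, where $u=\sinh\sigma=\tan(\theta/2)$ and $\theta\in(-\pi,\pi)$ is
the true anomaly. Put $k=u_\theta=(1+u^2)/2$. Write the variation of the shape as
$\zeta=a+ib$ in an oriented orthonormal eigenbasis of $D^2V$. The equation becomes
$$\zeta_{\theta\theta}+2i\zeta_\theta=k\,(\kappa_1a+i\kappa_2b)\,.$$
A bounded solution $z$ decays at both ends faster than $r^{-1/2}$, so $u\zeta$ and
$\zeta_\theta$ are bounded. No boundary terms appear in the following integrations by parts.
Taking the scalar product of the equation with $\zeta$, we get $\kappa_1I_1+\kappa_2I_2=0$,
where
\begin{align*}
I_1&=\int\left(|\zeta_\theta|^2+4ab_\theta+3ka^2\right)d\theta
=\int\frac{|(1+iu)\zeta_\theta-k(b-3ia)|^2}{2k}\,d\theta\,,\\
I_2&=\int\left(|\zeta_\theta|^2+4ab_\theta+3kb^2\right)d\theta
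=\int\frac{|(1+iu)\zeta_\theta-k(3b-ia)|^2}{2k}\,d\theta\,.
\end{align*}
Thus both squares vanish. Then $b-3ia=3b-ia$, and $\zeta=0$.
\end{proof}

\subsection{Bridges.}

For a motion $\gamma$ with $\omega=0$, let $\gamma^*$ be its reflection, run backwards in
time. We shall end our arcs on sections of one of the following two kinds.
\begin{enumerate}
\item The states whose shape crosses a given arc $C_k$ in a given direction. On this section
$Q\in\R^2$ denotes coordinates of $(r,\xi)$, and $P\in\R^2$ denotes linear coordinates of
$(\dot r,\dot\xi)$, which may depend on $Q$.
\item The states with $\dot r=0$ near the state of zero velocity with an Euler shape. Here
$Q=(\xi,\dot\eta)$ and $P=(\dot\xi,\eta)$.
\end{enumerate}
In both cases the section is transverse to the flow, and for $h=-1$ and a given small
$\omega$ a state of the section is determined by $(Q,P)$. If $\gamma$ ends at $(Q,P)$, then
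$\gamma^*$ starts on the same section at $(Q,-P)$.

A \textsl{bridge} is a continuous family of motions $\gamma_a\in\calW$, where $a$ runs over
the closure of a bounded open set $O\subset\R^2$, with the following two properties. First,
each $\gamma_a$ is stopped, before any further collision and at a time continuous in $a$, at
a point $(Q(a),P(a))$ of a fixed section. Second, the map
\begin{equation}\label{eq.F}
F(a,b)=\big(Q(a)-Q(b),\,P(a)+P(b)\big)
\end{equation}
has no zero on $\partial(O\times O)$, and $\deg(F,O\times O,0)\neq0$. At a zero of $F$, the
arcs $\gamma_a$ and $\gamma_b^*$ form a motion ejected from $L_+$ which collides at $L_-$.
Reflecting a bridge, we get one that goes from $L_-$ to $L_+$.

\begin{proposition}\label{p.gluing}
Fix finitely many bridges and a small $\delta>0$. For all small $\omega>0$, and for every
sequence $(B_n)_{n\in\Z}$ of these bridges, there is a bounded motion without collisions,
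defined on $\R$, with energy $-1$ and angular momentum $\omega$, which alternates between
arcs given by proposition \ref{p.passage} and outer arcs. The $n$-th outer arc follows a
member $\gamma_a$ of $B_n$ from $\gamma_a[\delta]$ to the section, and then the corresponding
part of some $\gamma_b^*$, both reflected if $n$ is odd. The error tends to zero with $\omega$
in the $C^1$ sense, uniformly in $n$ and in the sequence. If the sequence is periodic, the
motion can be chosen relative periodic, closing up after any given even period of the sequence.
\end{proposition}

\begin{proof}
Choose parameters $(a_n,b_n)\in\bar O_n\times\bar O_n$ for each $n$. Apply proposition
\ref{p.passage} to the pair $(\gamma_{b_n},\gamma_{a_{n+1}})$, in the southern hemisphere if
$n$ is even and in the northern one if $n$ is odd. Continue the resulting arc backwards to
the section of $B_n$, and forwards to the section of $B_{n+1}$, reflected for odd indices.
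By compactness and transversality this is possible for small $\omega$. The arcs fit together
if and only if the jumps $F_n^\omega\in\R^4$ of $(Q,P)$ at the sections all vanish.

Each $F_n^\omega$ is a continuous function of $(b_{n-1},a_n,b_n,a_{n+1})$. As $\omega\to0$ it
converges uniformly to the map $F_n(a_n,b_n)$ of the bridge $B_n$. Take $\omega$ so small that
$|F_n^\omega-F_n|$ is less than the minimum of $|F_n|$ on $\partial(O_n\times O_n)$. This
requirement does not depend on the sequence. For a sequence of even period $N$, take the
indices modulo $N$. The linear homotopy from $(F_n^\omega)_n$ to $(F_n)_n$ has no zero on the
boundary of $\prod_n(O_n\times O_n)$. The degree is therefore $\prod_n\deg F_n\neq0$, and
there is a zero.

An arbitrary sequence is a pointwise limit of periodic ones, and a diagonal extraction of the
parameters gives a solution of all the equations $F_n^\omega=0$. The outer arcs have durations
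bounded below, so the motion is defined for all time.
\end{proof}

\section{The minimal action from triple collision}\label{s.action}

In this section we assume that the three Euler shapes are spiraling.

\subsection{H\"older regularity and convexity.}

A \textsl{minimizer for} $y$ is a curve $\gamma:[0,1]\to X$ from $0$ to $y$ whose action is
$g(y)=\phi(0,y,1)$. By Marchal's theorem it is a motion on $(0,1)$, ejected from triple
collision. Clearly $g>0$ and $g(y)\geq|y|^2/2$.

Append to a minimizer for $y$ the path to $y'$ given by (\ref{eq.maderna}), and rescale the
time linearly to $[0,1]$. This gives
\begin{equation}\label{eq.holder}
|g(y)-g(y')|\leq C\,|y-y'|^{1/2}
\end{equation}
on bounded sets. Together with the lower semicontinuity of the action, (\ref{eq.holder}) yields
the following \textsl{compactness property}. If $y_n\to y$, then any sequence of minimizers for
the $y_n$ has a subsequence which converges uniformly to a minimizer for $y$. By the equations
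of motion, the convergence is $C^1$ on closed intervals where the limit has no collision. We
shall use this in particular when $y$ is a binary or the triple collision. Since
$U\geq V_0/r$, the minimizers for $y=0$ are homothetic and equilateral.

The potential is a strictly convex function of the squares $r_{ij}^2$, a fact familiar from
the theory of central configurations \cite{AC}. To exploit it, let the bodies move in $\R^4$.
A minimizer from $0$ has again no interior collision. Its angular momentum is zero, since its
initial part can be rotated freely. In Jacobi vectors this reads
$a\wedge\dot a+b\wedge\dot b=0$, so the four vectors span at most a plane, and the motion is
planar. Thus the minimal action from $0$ to a triangle in $\R^4$ is the value of $g$ at a
congruent planar triangle. Now, given planar curves $\gamma_0,\gamma_1$ and
$\theta\in(0,1)$, the curve
$\gamma=\sqrt{1-\theta}\,\gamma_0\oplus\sqrt\theta\,\gamma_1$ in $\R^4$ interpolates linearly
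their kinetic energies and their squared distances. Hence
\begin{equation}\label{eq.convex}
A(\gamma)\leq(1-\theta)A(\gamma_0)+\theta A(\gamma_1)\,,
\end{equation}
and for finite actions equality requires that $\gamma_0$ and $\gamma_1$ have the same mutual
distances at all times.

\begin{proposition}\label{p.unique}
Let $y\neq0$ be a collinear configuration, possibly with a binary collision. Then every
minimizer for $y$ has its shape in one open hemisphere for $0<t<1$. Exactly one of them,
$\gamma_y$, lies in the northern hemisphere, and it is ejected from $L_+$.
\end{proposition}

\begin{proof}
Suppose that a minimizer is collinear, say real. As $t\to0$ its shape tends to some $E_k$,
and $r^3\sim\frac92V(E_k)t^2$. Let $e$ be a real unit configuration orthogonal to the limiting
one. The second variation in the direction $if(t)e$, for $f$ supported near $t=0$, is
$$\int\Big(\dot f^2-\big(\tfrac29\mu_k+o(1)\big)\,t^{-2}f^2\Big)dt\,.$$
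As $\frac29\mu_k>\frac14$, and $\frac14$ is the best constant in Hardy's inequality, it takes
negative values (this is the argument of \cite{BS}). So no minimizer is collinear.

If there were a syzygy at $t_0<1$, reflecting the part before $t_0$ would give another
minimizer. It would be smooth at $t_0$, hence tangent to the equator, hence collinear. Thus
the shape stays in an open hemisphere, and its limit at $t=0$ is the Lagrange shape of that
hemisphere. Uniqueness follows from the equality case of (\ref{eq.convex}).
\end{proof}

Fix $k$, and let $S=(0,+\infty)\times C_k$ be the sector of collinear configurations of type
$k$. For $y\in S$, let $h(y)$ be the energy of $\gamma_y$, and let $v(y)$, $\dot\xi(y)$ be the
values of $v$, $\dot\xi$ at $t=1$. These functions are continuous, by uniqueness and the
compactness property. By (\ref{eq.virial}),
\begin{equation}\label{eq.energy}
3h(y)=2|y|^{1/2}v(y)-g(y)\,.
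\end{equation}

\begin{lemma}\label{l.boundary}
(i) We have $|y|^{1/2}v(y)\geq2(g(y)-g(0))$ and $3h(y)\geq3g(y)-4g(0)$.\\
(ii) There is $c>0$ such that $v(y)\leq-c$ whenever $|y|$ is small.\\
(iii) If $|y|$ stays in a compact subset of $(0,+\infty)$, and the shape of $y$ is close enough
to an end of $C_k$, then $\dot\xi(y)$ is nonzero and points towards that end.
\end{lemma}

\begin{proof}
By (\ref{eq.convex}), the function $\lambda\mapsto g(\sqrt\lambda\,y)$ is convex on
$[0,+\infty)$. Varying $\gamma_y$ near $t=1$, we see that it is touched from above at
$\lambda=1$ by a smooth function with derivative $\frac12|y|^{1/2}v(y)$. Hence
\begin{equation}\label{eq.tangent}
g(\sqrt\lambda\,y)\geq g(y)+\tfrac12(\lambda-1)\,|y|^{1/2}v(y)\qquad(\lambda\geq0)\,.
\end{equation}
Taking $\lambda=0$ and using (\ref{eq.energy}), we obtain (i).

Let $\gamma_0$ be a minimizer for $0$, and compare it with the curve $\gamma_0(t)\oplus ty$ in
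$\R^4$. The kinetic part of the action grows by $|y|^2/2$, and no distance decreases. Near
$t=1$ the distances of $\gamma_0$ are of order $(1-t)^{2/3}$. So, on a final interval of length
$c_1|y|^{3/2}$, the term of $U$ corresponding to the extreme bodies of $y$ decreases by at least
$c_2/|y|$. Thus $g(y)\leq g(0)-c_3|y|^{1/2}$ for small $y$, where the $c_i$ are positive
constants. On the other hand $g(y)\geq g(0)-C|y|^{1/2}$ by (\ref{eq.holder}). For fixed
$\lambda$ and small $y$, inequality (\ref{eq.tangent}) now gives
$$\tfrac12(\lambda-1)\,v(y)\leq C-c_3\lambda^{1/4}\,,$$
and (ii) follows by choosing $\lambda$ large.

For (iii), let $y_n\in S$ tend to a binary collision $y\neq0$, say of the bodies $1$ and $2$.
Then $\gamma_{y_n}\to\gamma_y$, and by \ref{ss.binary} the convergence holds up to $t=1$ in the
regularized variables. The curve $w$ of $\gamma_y$ reaches $0$ from inside a quadrant,
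transversally to both axes. The curve of $\gamma_{y_n}$ stays in this quadrant until it ends
on one of its sides, with nearly the same velocity. At that point $|w|^2\frac d{dt}|w|$ is
negative and bounded away from zero, while $\dot\rho$ is bounded. Thus $r_{12}/\rho$ is
decreasing at $t=1$, which is the assertion.
\end{proof}

\subsection{Proof of theorem \ref{thm.syzygy}.}

Let $\calN=\{y\in S\mid h(y)<0\}$. This open set is bounded, by lemma \ref{l.boundary} (i).
For $y\in\calN$ we rescale $\gamma_y$ to energy $-1$. The resulting family in $\calW$ is
continuous: if $y_n\to y$, the states converge at any small time $t_0$, and by lemma
\ref{l.sundman} they lie in the local unstable manifold. The rescaled motion ends at its first
syzygy. In the coordinates $Q=(r,\xi)$ and $P=(v,r^{3/2}\dot\xi)$, its endpoint is
$$Q(y)=\big(|h(y)|\,|y|,\,\xi(y)\big)\,,\qquad P(y)=\big(v(y),\,|y|^{3/2}\dot\xi(y)\big)\,.$$

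\begin{proposition}\label{p.bridge}
There is an open set $O$, with compact closure in $\calN$, over which this family is a bridge.
\end{proposition}

\begin{proof}
We first show that the zeros of the map (\ref{eq.F}) form a compact subset of
$\calN\times\calN$. Consider a sequence of zeros $(y_n,y_n')$. Then $y_n$ and $y_n'$ have the
same shape, the same value of $h(y)|y|$, and opposite values of $P$. In particular the two
minimizers end with the same value $\Lambda_n$ of $\Lambda=v^2-2hr$.

Suppose that $y_n'\to0$. By lemma \ref{l.boundary} (ii) we have $v(y_n')<0<v(y_n)$, so
$|y_n|$ is bounded away from zero. By (i), $h(y_n')$ is bounded. It follows that
$h(y_n)\to0$. The curves $\gamma_{y_n}$ are uniformly bounded and their shapes reach the
equator, so lemma \ref{l.sundman} gives $\Lambda_n>2V_0+\epsilon$ with a fixed $\epsilon>0$.
On the other hand, a subsequence of $\gamma_{y_n'}$ converges to a minimizer for $0$, along
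which $\Lambda=2V_0$. Choose $t_1<1$ such that $U+2h>0$ along $\gamma_{y_n'}$ on $[t_1,1]$ for
large $n$. On this interval $r\dot r$ increases and ends with a negative value. Hence $v<0$
there, and $\Lambda$ decreases. This gives $\limsup\Lambda_n\leq2V_0$, a contradiction.

Thus $|y_n|$ and $|y_n'|$ stay in a compact subset of $(0,+\infty)$. By (iii) their common
shape stays away from the ends of $C_k$. So a subsequence converges to some
$(y,y')\in S\times S$. One of these two points has $v\leq0$, and then negative energy by
(\ref{eq.energy}). Since $h(y)|y|=h(y')|y'|$, both lie in $\calN$. This proves the compactness.

Take $O$ such that $O\times O$ contains all the zeros. The map $P$ is defined on the whole of
$S$. Its zeros lie in $\calN$ by (\ref{eq.energy}), hence in $O$. By lemma \ref{l.boundary},
$P$ points outwards along the four sides of a large rectangle in the coordinates $(|y|,\xi)$.
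Therefore $\deg(P,O,0)=1$.

We conclude with Borsuk's parity argument (see \cite{IV}). The map $F$ is equivariant for the
involutions $(a,b)\mapsto(b,a)$ and $(F_1,F_2)\mapsto(-F_1,F_2)$, and its restriction to the
fixed spaces is $2P$. Approximate $F$ by a smooth equivariant map with nondegenerate zeros.
Those outside the diagonal come in pairs. Hence $\deg(F,O\times O,0)$ has the parity of
$\deg(P,O,0)$, and it is odd.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm.syzygy}.]
By proposition \ref{p.euler} the three Euler shapes are spiraling. So we have a bridge for each
$k\in\{1,2,3\}$, whose members end at their first syzygy, which is transverse and of type $k$.
Apply proposition \ref{p.gluing} to the given sequence of symbols. For small $\omega$ each
outer arc has exactly one syzygy, of the prescribed type, and the other arcs have none.
\end{proof}

\section{Arbitrary masses}\label{s.all}

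Number the bodies so that $m_2$ is the smallest mass. Then $E_2$ is spiraling, by proposition
\ref{p.euler}. The set
$$\calD=\Sh\setminus(\bar C_1\cup\bar C_3)$$
is an open disc containing $L_\pm$ and $C_2$. The class of a loop in $\Sh_0$ is therefore
determined by the sequence of its directed crossings of $C_1$ and $C_3$. We will construct a
bridge for each of these four crossings, and one which stays in $\calD$. Until the final proof
we have $\omega=0$.

Near the rest point of $E_2$ we use the time $\sigma=\int v\,d\tau$, so that $dr/d\sigma=r$.
Choose linear coordinates $z=(z_+,z_-,z_0)\in\R\times\R\times\C$, with $z_\pm$ depending on
$(\xi,\xi')$ and $z_0$ on $(\eta,\eta')$, such that
\begin{equation}\label{eq.box}
\frac{dz_\pm}{d\sigma}=\lambda_\pm z_\pm+O\big(|z|(r+|z|)\big)\,,\qquad
\frac{dz_0}{d\sigma}=\big(-\tfrac14+i\alpha\big)z_0+R(r,z)z_0\,.
\end{equation}
Here $\lambda_-<0<\lambda_+$, and $R=O(r+|z|)$ is a real linear map; the second equation has
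this form because the set $z_0=0$ of collinear states is invariant. Fix a small box
$$\calB=\{\,|z_+|,|z_-|,|z_0|\leq\epsilon\,,\ 0\leq r\leq r_0\,\}\,,\qquad r_0\leq\epsilon\,.$$
Orbits can leave it only through the faces $z_+=\pm\epsilon$ and $r=r_0$, and they do so
transversally. For $|\chi|<\epsilon$, let $c_\chi$ be the motion of energy $-1$ in the local
unstable manifold for which $z_+=\chi$ when $r=r_0$. It is collinear, and we let its ejection
take place at $t=0$. Any given motion of energy $-1$ ejected from $E_2$ is of this form if
$r_0$ is small enough.

\subsection{Collinear minimizers.}

We use the variables of \ref{ss.binary}. Minimization on the line with a collision at the end
of the time interval was used in \cite{Venturelli-Schubart} for Schubart's orbit.

\begin{proposition}\label{p.collinear}
For small $r_0$, there is $\chi_*$ such that the first collision of $c_{\chi_*}$ after its
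ejection is a binary collision of the bodies $1$ and $2$, at which $\dot\rho=0$. The values of
$\rho$ and $\dot\rho$ at the corresponding collision of $c_\chi$ both have nonzero derivative at
$\chi=\chi_*$. The same holds with the bodies $1$ and $3$ exchanged.
\end{proposition}

\begin{proof}
Minimize the action among the real curves $\gamma$ on $[0,1]$ which satisfy
$x_1\leq x_2\leq x_3$, start at $0$, and end with $r_{12}=0$. The homothetic motion from $0$ to
$0$ is a competitor of finite action, so a minimizer exists. Compare it with
$\gamma+\varepsilon f(t)e$, where $\varepsilon>0$, $f\geq0$ is smooth, $e_1\leq e_2\leq e_3$,
and the boundary conditions are respected. The kinetic part changes by $O(\varepsilon)$, and no
distance decreases. By monotone convergence, $\int fr_{ij}^{-2}dt<+\infty$ whenever
$e_i\neq e_j$. But a collision at $t_0$ implies $r_{ij}^2\leq C|t-t_0|$. Hence there is no
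collision for $0<t<1$ and, taking $e_1=e_2<e_3$, only the bodies $1$ and $2$ collide at $t=1$.
Varying the endpoint gives $\dot\rho(1)=0$. Then $h<0$ by (\ref{eq.virial}), and after
rescaling we get $c_{\chi_*}$.

Let $J=\partial_\chi c_\chi$ at $\chi_*$, the derivative being taken at fixed $t$. We first
find its direction for small $t$. Let $q(r)$ be the derivative $\partial_\chi\xi$ at fixed $r$.
The unstable manifold is tangent to the $(r,z_+)$-plane, so $q\neq0$ for small $r$,
$d\log|q|/d\log r\to\lambda_+$, and $\partial_\chi\xi'=O(q)$. Since $\nabla V$ and $s'$ tend to
zero, the energy relation gives $\partial_\chi v=o(q)$. From $t=\int_0^rv^{-1}r^{1/2}dr$ we get
$\partial_\chi t=o(tq)$. Therefore $J=rq\,(e+o(1))$, where $e\neq0$ is orthogonal to the Euler
configuration. The coordinates $(r_{12},\rho)$ are orthogonal, and both are positive at the Euler
configuration. So the two components of $e$ have opposite signs.

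Changing the sign of $\chi$ if necessary, the vector
$D=(-\partial_\chi r_{12},\partial_\chi\rho)$ has positive components for small $t$, and tends
to $0$ with $t$. In these coordinates the diagonal entries of $D^2U$ are positive, and
$$\frac{\partial^2U}{\partial r_{12}\,\partial\rho}=
-\frac{2m_1m_2m_3}{m_1+m_2}\left(r_{23}^{-3}-r_{13}^{-3}\right)<0\,.$$
Thus $\ddot D$ is the product of $D$ by a matrix with positive entries. It follows that both
components of $D$ are positive, increasing and convex until the collision.

The collision time $T(\chi)$ is smooth, by regularization. We have $T'(\chi_*)\leq0$, because
otherwise $\partial_\chi r_{12}$ would tend to $+\infty$ at the collision. At that instant
$\dot\rho=0$, and $\ddot\rho$ is finite and negative. The two derivatives in the statement are
then $\partial_\chi\rho>0$ and $\partial_\chi\dot\rho+\ddot\rho\,T'>0$.
\end{proof}

\subsection{From Lagrange to Euler.}

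Take a small round circle $s_\varphi$ about $L_+$, with angular parameter $\varphi\in\R$. Let
$\gamma_{\varphi,\varrho}$ be the orbit of (\ref{eq.reduced}) which at $\tau=0$ is the point of
the local unstable manifold of $L_+$ over $(r,s)=(\varrho,s_\varphi)$. It belongs to $\calW$ if
$\varrho>0$.

\begin{proposition}\label{p.connection}
There are a compact interval $I$, an interior point $\varphi_0$, and a time $\tau_1$ with the
following properties. For $\varphi\in I$, the orbit $\gamma_{\varphi,0}$ has its shape in $\calD$
up to the time $\tau_1$, when it lies in $\calB$ with $|z_+|,|z_-|,|z_0|<\epsilon$. It stays in
$\calB$ forever if and only if $\varphi=\varphi_0$. For the two ends of $I$, it leaves $\calB$
through opposite faces $z_+=\pm\epsilon$.
\end{proposition}

\begin{proof}
The orbits of (\ref{eq.reduced}) in $r=0$ represent the motions of zero energy up to scaling.
Along them $v'=\frac12|s'|^2=V-\frac12v^2$. We only consider states with $v>\sqrt{2V_0}$, such
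as those of the orbits $\gamma_{\varphi,0}$. Their future shapes avoid $L_\pm$.

If such a motion has no collision in the future, then it is defined for all later $t$, and its
shape converges to a point of the equator. Indeed, if $v\to+\infty$, then $V\to+\infty$ and the
limit is a binary collision. If $v$ has a finite limit $v_\infty$, then $r=O(t^{2/3})$, so that
$\tau\to+\infty$ and $\liminf V=v_\infty^2/2$. Since $dv=\frac12|s'||ds|$, each passage between
two given levels of $V$ above $v_\infty^2/2$ increases $v$ by a fixed amount. Hence
$V\to v_\infty^2/2$ and $s'\to0$, and the orbit converges to an Euler rest point.

Lift the shapes to the universal cover of $\Sh\setminus\{L_\pm\}$, continuously in $\varphi$.
The equator lifts to a line. Fix a lift $\tilde C$ of $C_2$; its complement in this line
consists of two closed half lines $\Gamma_-$ and $\Gamma_+$. The \textsl{exit point} of a lifted
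state is the first point at which its shape meets $\Gamma_-\cup\Gamma_+$ or, if there is none,
the limit of its shape. The state is \textsl{left} or \textsl{right} if this point lies in
$\Gamma_-$ or $\Gamma_+$ respectively. Otherwise it is \textsl{neutral}: its shape stays in
$\calD$, and it converges to the rest point of $E_2$ over $\tilde C$.

We claim that the states close to a left state are left, provided that the given state is either
not collinear or collinear over $\tilde C$; and likewise for right states. There are four cases.
\begin{enumerate}
\item The exit point is reached at a syzygy. Then the crossing is transverse.
\item It is reached at a binary collision. By \ref{ss.binary}, the motion is transverse to an
axis of the $w$-plane which corresponds to a part of $\Gamma_-$, and nearby motions meet this
axis.
\item It is a binary collision, approached as $t\to+\infty$. Nearby motions acquire a large value
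of $v$. After that, the inequality $V\geq v^2/2$ confines their shapes near this point.
\item It is a lift of some $E_k$, approached as $t\to+\infty$. Then eventually there are no
syzygies, and the angles $\psi_1,\psi_2$ of lemma \ref{l.trap} below are positive and tend to
zero. Each has a negative derivative at arbitrarily late times, and by the first part of the
lemma this sign persists. So the hypothesis of the second part holds at some time, and it holds
for nearby motions too. The shapes with angle at least $\pi/2$ at the body $k$ form a closed
disc, which avoids $L_\pm$ and meets the equator in $\bar C_k$. The nearby exit points therefore
lie in the same lift of $\bar C_k$.
\end{enumerate}
This proves the claim.

The two unstable branches of the rest point of $E_2$ in $r=0$ are collinear. They are not
neutral, since $v$ increases. An orbit which spends a long time in $\calB$ leaves it close to
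one of these branches. By the claim, its type is then determined by the face through which it
leaves.

Replacing $\varphi$ by $\varphi+2\pi n$ moves the lifted orbit by a deck transformation. For
large $|n|$, its first point on the lifted equator, or its limit if there is none, lies in
$\Gamma_-$ or in $\Gamma_+$ according to the sign of $n$. So, with a suitable orientation, there
is a left parameter $\varphi_-$ smaller than some right parameter. Let $\varphi_0$ be the
infimum of the right parameters greater than $\varphi_-$. By the claim it is neutral. Choose
$\tau_1$ such that $|z_+|,|z_-|,|z_0|<\epsilon$ along $\gamma_{\varphi_0,0}$ from then on.

The local stable manifold of the Euler rest point is an analytic hypersurface of $\{r=0\}$, and
the curve $\varphi\mapsto\gamma_{\varphi,0}(\tau_1)$ is analytic. This curve is not contained in
the hypersurface, because right parameters accumulate at $\varphi_0$. So the intersection at
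$\varphi_0$ is isolated, and the other nearby parameters are not neutral. Those below
$\varphi_0$ are left and those above are right. They therefore leave $\calB$ through opposite
faces, and any small interval $I$ about $\varphi_0$ will do.
\end{proof}

In the fourth case we relied on the following fact. Let $\psi_1\in[0,\pi]$ be the angle between
$x_k-x_i$ and $x_j-G_{ik}$, where $\{i,j,k\}=\{1,2,3\}$. Define $\psi_2$ in the same way with
$i$ and $j$ exchanged. Both angles vanish on $C_k$.

\begin{lemma}\label{l.trap}
Consider a motion with $\omega=0$ on a time interval without syzygies or collisions.\\
(i) While the angle of the triangle at the body $k$ is obtuse, each of the inequalities
$\dot\psi_1<0$ and $\dot\psi_2<0$ is preserved in forward time.\\
(ii) If at some time $\psi_1+\psi_2<\pi/2$, $\dot\psi_1<0$ and $\dot\psi_2<0$, then this angle
is obtuse on the rest of the interval.
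\end{lemma}

\begin{proof}
The Jacobi vectors $a=x_k-x_i$ and $b=x_j-G_{ik}$ have opposite angular momenta. So the angular
momentum of $a$, suitably oriented, is $f\dot\psi_1$ with $f>0$. Its derivative is the torque
$$\frac{\partial U}{\partial\psi_1}=-\frac{m_1m_2m_3}{m_i+m_k}\,|a|\,|b|\,
\left(r_{jk}^{-3}-r_{ij}^{-3}\right)\sin\psi_1\,,$$
which is negative when $r_{ij}$ is the longest side. The same holds for $\psi_2$, and (i)
follows. Next, $\psi_1$ is an exterior angle of the triangle with vertices $x_i,G_{ik},x_j$, so
it exceeds the angle at the body $i$. Likewise $\psi_2$ exceeds the angle at the body $j$. Hence
$\psi_1+\psi_2<\pi/2$ forces an obtuse angle at $k$, and (ii) follows from (i).
\end{proof}

\subsection{Proof of theorem \ref{thm.classes}.}

For $\varphi\in I$ and small $\varrho>0$, follow $\gamma_{\varphi,\varrho}$ from the time
$\tau_1$ until it leaves $\calB$, and let $\chi(\varphi,\varrho)$ be the value of $z_+$ at that
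moment. This function is continuous, and it takes the values $\epsilon$ and $-\epsilon$ at the
ends of $I$. If $|\chi|<\epsilon$, the orbit leaves through $r=r_0$.

\begin{lemma}\label{l.spiral}
Let $\varrho\to0$, and let $\varphi\in I$ vary in such a way that
$\chi(\varphi,\varrho)\to\chi\in(-\epsilon,\epsilon)$. Then the state at $r=r_0$ tends to that of
$c_\chi$, and its component $z_0$ is
$$z_0=Y(\chi)\big(\varrho^{1/4-i\alpha}\big)+o(\varrho^{1/4})\,,$$
where $Y(\chi)$ is an invertible real linear map of $\C$, continuous in $\chi$.
\end{lemma}

\begin{proof}
Let $[\sigma_0,\sigma_1]$ be the interval considered. The size at $\sigma_0$ is of order
$\varrho$, so $\sigma_1-\sigma_0\to+\infty$. Any limit of the initial states stays in $\calB$
for all positive times, hence $\varphi\to\varphi_0$. Any limit of the final states stays in
$\calB$ for all negative times, hence it lies on $c_\chi$. As for every orbit which remains near
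a hyperbolic rest point, there are fixed $C,\beta>0$ such that
$$r+|z|\leq C\big(e^{-\beta(\sigma-\sigma_0)}+e^{-\beta(\sigma_1-\sigma)}\big)\,.$$
By (\ref{eq.box}), the function $r^{1/4-i\alpha}z_0$ is therefore constant on
$[\sigma_0+T,\sigma_1-T]$, up to a relative error $O(e^{-\beta T})$.

For the same reason $e^{(1/4-i\alpha)\sigma}z_0$ has a limit along $\gamma_{\varphi_0,0}$, and
the limit is nonzero because this orbit is not collinear. The quotient $r(\sigma_0)/\varrho$ has
a positive limit. So the constant above is $\varrho^{1/4-i\alpha}$ times a fixed nonzero complex
number, up to an error which vanishes when we let $\varrho\to0$ and then $T\to+\infty$.

Finally, on $[\sigma_1-T,\sigma_1]$ the coefficient $R$ converges to its value along $c_\chi$.
There $R$ is integrable at $-\infty$, locally uniformly in $\chi$. So for the limiting linear
equation, the value of $z_0$ at $r_0$ is an invertible linear function, continuous in $\chi$, of
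the limit of $r^{1/4-i\alpha}z_0$ as $r\to0$. The lemma follows by composing these three steps.
\end{proof}

\begin{proposition}\label{p.five}
For $k\in\{1,3\}$ and for each of the two directions of crossing, there is a bridge whose members
have their shapes in $\calD$ until they end on $C_k$ in that direction. There is also a bridge
whose members have their shapes in $\calD$ throughout.
\end{proposition}

\begin{proof}
By symmetry we may take $k=1$. The motion $c_{\chi_*}$ of proposition \ref{p.collinear} reaches
$w=0$ along the positive real axis. Consider the section $\mathrm{Re}\,w=0$ of the regularized
flow, with the coordinates
$$(q_1,p_1)=(\rho,\dot\rho)\,,\qquad (q_2,p_2)=(\mathrm{Im}\,w,\,|w|^2\,\mathrm{Im}\,\dot w)\,.$$
Each of its halves $q_2>0$ and $q_2<0$ is a section of the first kind over $C_1$, with
$Q=(q_1,q_2)$ and $P=(p_1,p_2)$. The two halves correspond to the two directions of crossing.
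Near $c_{\chi_*}$ the flow defines a diffeomorphism from $r=r_0$ to this section, which sends
$z_0=0$ to $q_2=p_2=0$.

Put $\varrho=e^{-(\vartheta+2\pi n)/\alpha}$, with $n$ a large integer. By lemma \ref{l.spiral},
if $\chi=\chi(\varphi,\varrho)$ is close to $\chi_*$ and $\vartheta$ is bounded, then
$\gamma_{\varphi,\varrho}$ reaches the section at a point such that
$$(q_1,p_1)=(q_1(\chi),p_1(\chi))+o(1)\,,\qquad
e^{\pi n/2\alpha}\,(q_2,p_2)=W(\chi,\vartheta)+o(1)\,,$$
uniformly as $n\to\infty$. Here $(q_1(\chi),p_1(\chi))$ is the point reached by $c_\chi$, and
$W(\chi,\vartheta)=(W_1,W_2)$ is the image of $e^{(i-1/4\alpha)\vartheta}$ by an invertible
linear map continuous in $\chi$. Before this moment the shape stays in $\calD$. For
$\chi=\chi_*$ the curve $W$ is a spiral. Choose $\vartheta_*$ at which $W_2=0$ and $W_1$ has the
sign required by the given direction.

Let $\Pi$ be a small open square centered at $(\chi_*,\vartheta_*)$. For two points
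$a=(\chi,\vartheta)$ and $b=(\hat\chi,\hat\vartheta)$ of $\bar\Pi$, set
$$\tilde F=\big(q_1(\chi)-q_1(\hat\chi),\ p_1(\chi)+p_1(\hat\chi),\
W_1(a)-W_1(b),\ W_2(a)+W_2(b)\big)\,.$$
We claim that the center is the only zero of $\tilde F$, and that it has degree $\pm1$. By
proposition \ref{p.collinear}, the first two components have a single and nondegenerate zero
$\chi=\hat\chi=\chi_*$. By a homotopy we may then set $\chi=\hat\chi=\chi_*$ in the last two.
Near $\vartheta_*$ the spiral is a graph $W_1=G(W_2)$, so it suffices to show that $G(p)-G(-p)$
has an isolated zero at $p=0$, where it changes sign. This is clear if $G'(0)\neq0$. Suppose that
$G'(0)=0$. Both components of $W$ solve
$W_{\vartheta\vartheta}+2dW_\vartheta+(1+d^2)W=0$, where $d=1/4\alpha$. Normalizing them by
$W_1=1$ and $\partial_\vartheta W_2=1$ at $\vartheta_*$, we find
$$G(p)=1-\tfrac12(1+d^2)\,p^2-\tfrac23d(1+d^2)\,p^3+O(p^4)\,,$$
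and the claim follows.

Now let $O$ be the set of pairs $(\varphi,\vartheta)$, with $\varphi\in I$, whose image
$\Psi(\varphi,\vartheta)=(\chi(\varphi,\varrho),\vartheta)$ lies in $\Pi$. The map $\Psi$ sends
$\partial O$ into $\partial\Pi$. It has degree $\pm1$ over $\Pi$, because $\chi$ takes the values
$\pm\epsilon$ at the ends of $I$. Up to the order and a rescaling of its components, the map
(\ref{eq.F}) of our family is $\tilde F\circ(\Psi\times\Psi)+o(1)$. For large $n$ it has degree
$\pm1$, and $q_2$ has the required sign on $\bar O$. So we have a bridge.

For the last bridge, replace $c_{\chi_*}$ by the homothetic motion $c_0$. Use the section of the
second kind, with $(q_1,p_1)=(\xi,\dot\xi)$ and $(q_2,p_2)=(\dot\eta,\eta)$. The variation
$q=\partial_\chi\xi$ satisfies $\frac d{dt}(r^2\dot q)=(1+2\mu_2)V(E_2)\,q/r$, and $q\dot q>0$
near the ejection. Hence $q\dot q>0$ at the section. This replaces proposition
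\ref{p.collinear}, and the rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm.classes}.]
Write the given class as a cyclic sequence of directed crossings of $C_1$ and $C_3$. Add empty
symbols so that its length is even and positive. To an empty symbol we assign the last bridge of
proposition \ref{p.five}. To a crossing in an even position we assign the corresponding bridge.
To a crossing in an odd position we assign the bridge with the opposite direction, since it will
be reflected. For small $\omega$, proposition \ref{p.gluing} gives a relative periodic motion
whose shape leaves $\calD$ only at the prescribed crossings. Only five bridges are used, so the
bound on $\omega$ does not depend on the class.
\end{proof}

\section{The Euler configurations}\label{s.euler}

We end with the estimate of $\mu_k$ used in both theorems. Let $M=m_1+m_2+m_3$.

\begin{proposition}\label{p.euler}
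We have $\mu_k-1>\frac78\,(M-m_k)/M$. In particular, $E_k$ is spiraling if
$m_k\leq6(M-m_k)$.
\end{proposition}

\begin{proof}
Take $k=2$. Let $a=r_{12}$ and $b=r_{23}$ be the distances of the Euler configuration $x$,
normalized by $a+b=1$. We may assume that $a\geq b$. Define an operator on real configurations by
$(Ky)_i=\sum_{j\neq i}m_jr_{ij}^{-3}(y_i-y_j)$. The Hessian of $U$ at $x$ is $2K$ in the real
directions and $-K$ in the imaginary ones. The eigenvalues of $K$ are $\lambda$, with eigenvector
$x$, and $\lambda\mu_2$. In the coordinates $(y_2-y_1,y_3-y_2)$,
$$K=\begin{pmatrix}(m_1+m_2)a^{-3}+m_3&-m_3(b^{-3}-1)\\
-m_1(a^{-3}-1)&(m_2+m_3)b^{-3}+m_1\end{pmatrix}.$$
The first row applied to $(a,b)$ gives
$$\lambda a=(m_1+m_2)a^{-2}+m_3(1-b^{-2})<Ma^{-2}\,.$$
Using both rows to express the trace, we get
$$\lambda(\mu_2-1)=m_1(1+a^{-1}+a^{-2})+m_3(1+b^{-1}+b^{-2})\,.$$
Therefore $\mu_2-1>(a+a^2+a^3)(m_1+m_3)/M$, and it only remains to recall that $a\geq1/2$.
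\end{proof}

The proof of theorem \ref{thm.syzygy} uses the masses only through the spiraling of the three
Euler shapes, so it applies beyond the stated range. For instance, if $m_1=m_3=1$, then
$a=b=1/2$, and the formulas above give
$$\mu_2=1+\frac{7}{1+4m_2}\,.$$
In this case $E_1$ and $E_3$ are always spiraling, and every syzygy sequence is realized as soon
as $m_2<55/4$. For larger $m_2$, theorem \ref{thm.classes} still gives all the free homotopy
classes, but we do not know whether all the syzygy sequences occur.

\end{document}
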